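# Temperature chaos in the Sherrington–Kirkpatrick model: the seventh-power law and the constant 12/35

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sample two configurations of the zero-field Sherrington–Kirkpatrick model, with the same disorder, at distinct temperatures $T_1,T_2<1$. Let $I(r)$ be the exponential cost of an overlap $r$ between them. Rizzo and Crisanti predicted in 2003 that $I(r)\approx\frac{12}{35}|r|^7(T_1-T_2)^2$ near the critical temperature. Aronow and Lopatto recently proved that the overlap tends to zero. We prove the prediction, with its constant, by matching upper and lower bounds. We also find the exact asymptotics of $I$ at zero for every pair of distinct subcritical temperatures. The exponent is an odd integer, at least seven, and for fixed $T_1$ it equals seven outside a discrete set of $T_2$. After a dilation, the two Parisi solutions agree through fourth order at the origin, and the first derivative at which they differ determines the cost. One bound uses a rank-one path in the Guerra–Talagrand inequality. The other constructs two TAP states from Brownian motions that decorrelate at an explicit rate.

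## 1. Introduction

### 1.1 The cost of an overlap between two temperatures

For $x,x'\in\mathbb R^N$ put $H_N(x)=(2N)^{-1/2}\sum_{i,j}g_{ij}x_ix_j$, with independent standard Gaussian $g_{ij}$, and $R(x,x')=x\cdot x'/N$. Let $F(\beta)$ be the limit of $N^{-1}\mathbb E\log\sum_{\sigma\in\{-1,1\}^N}e^{\beta H_N(\sigma)}$. For two inverse temperatures define
$$Z_N(r,\varepsilon)=\sum_{|R(\sigma,\sigma')-r|<\varepsilon}e^{\beta_1H_N(\sigma)+\beta_2H_N(\sigma')},$$
$$I(r)=F(\beta_1)+F(\beta_2)-\lim_{\varepsilon\downarrow0}\lim_{N\to\infty}\frac1N\mathbb E\log Z_N(r,\varepsilon).$$
Reading the inner limit as a lower or an upper limit gives the same value [Pan18, Theorem 2 and Lemma 2]. By Gaussian concentration, $I$ is the quenched rate function of the overlap under the product of the two Gibbs measures. It is even and nonnegative. How fast does it leave zero when $\beta_1\ne\beta_2$?

The effect is very weak. Rizzo [Riz01] found no cost through fifth order in the replica expansion at the critical point, and simulations did not detect it [BM02]. Rizzo and Crisanti [RC03, (18)] pushed the expansion to ninth order and obtained, for $\beta_i^{-1}=1-\tau_i$,
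$$I(r)\approx\tfrac{12}{35}\,|r|^7(\tau_1-\tau_2)^2.\tag{1.1}$$
They could not solve their saddle-point equations. They derived (1.1) from a variational ansatz and expected it to be exact.

On the rigorous side, Panchenko proved temperature chaos for generic even mixtures [Pan16]. Aronow and Lopatto proved that the overlap tends to zero in the present model [AL26a, Section 9]. These theorems concern the limiting law of the overlap. Panchenko also expressed $I$ as a variational problem over matrix-valued paths, and noted that the analysis of this problem was open [Pan18]. This paper proves (1.1) and determines its analogue throughout the spin glass phase.

### 1.2 The Parisi solution in normal form

For a probability measure $\zeta$ on $[0,1]$ with distribution function $\alpha$, let $\Phi=\Phi_\zeta$ solve
$$\Phi_t+\tfrac{\beta^2}2\bigl(\Phi_{xx}+\alpha\Phi_x^2\bigr)=0,\qquad\Phi(1,x)=L(x):=\log2\cosh x.\tag{1.2}$$
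Then $F(\beta)$ is the minimum of $\Phi_\zeta(0,0)-\frac{\beta^2}2\int_0^1t\alpha(t)\,dt$ [Tal06], attained at a unique measure $\zeta_\beta$ [AC15b]. Write $\alpha_\beta$ and $\Phi_\beta$ for the corresponding functions. Put
$$dX_t=\beta^2\alpha\Phi_x(t,X_t)\,dt+\beta\,dB_t,\quad X_0=0,\qquad M_t=\Phi_x(t,X_t),\qquad\Gamma(t)=\mathbb EM_t^2.$$
We use four known facts.

- **(F1)** $\Phi$ is even in $x$, $|\Phi_x|\le1$ and $0<\Phi_{xx}\le1$. Each spatial derivative of positive order is continuous and bounded, uniformly in $\zeta$ and in bounded $\beta$. Along $X$ one has $dM=\beta\Phi_{xx}\,dB$, $\Gamma'=\beta^2\mathbb E\Phi_{xx}^2$, and $\Gamma'$ is Lipschitz with $\Gamma''=\beta^4\mathbb E(\Phi_{xxx}^2-2\alpha\Phi_{xx}^3)$ almost everywhere [AC15a].
- **(F2)** For $\zeta_\beta$, one has $\Gamma(t)=t$ on the support, and $\int_0^1(\tilde\alpha-\alpha_\beta)(\Gamma(t)-t)\,dt\ge0$ for every distribution function $\tilde\alpha$ [Che17].
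- **(F3)** For $\beta>1$, $\operatorname{supp}\zeta_\beta=[0,q_\beta]$ with $0<q_\beta<1$. The measure consists of a density that is smooth on $[0,q_\beta]$ and an atom of mass at least $\sqrt2-1$ at $q_\beta$ [Lop26, Theorems 1.1 and 1.2].
- **(F4)** $\Phi_{xxxx}(0,0)<0$ [Pei26, Lemma 4.4]; see also [AL26b, Lemma 7.1].

For $\beta>1$ put $J_n(\beta)=\partial_x^n\Phi_\beta(0,0)$ and
$$\lambda=\frac2{\beta^3|J_4|},\qquad w=\beta\lambda,\qquad\phi(t,y)=\frac1w\Phi_\beta\bigl(\lambda t,\beta\sqrt\lambda\,y\bigr),\qquad\gamma(t)=w\,\alpha_\beta(\lambda t).$$
We call $\phi$ the *normal form* and write $u,U,V$ for its first three derivatives in $y$. With $Y_t=X_{\lambda t}/(\beta\sqrt\lambda)$ and a rescaled Brownian motion,
$$\phi_t+\tfrac12(\phi_{yy}+\gamma\phi_y^2)=0,\qquad dY=\gamma u\,dt+dB,\qquad du(t,Y_t)=U(t,Y_t)\,dB.\tag{1.3}$$
By (F1)–(F3), for $0\le t<q_\beta/\lambda$ and along $Y$,
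$$\mathbb Eu^2=t,\qquad\mathbb EU^2=1,\qquad\gamma(t)=\frac{\mathbb EV^2}{2\,\mathbb EU^3}.\tag{1.4}$$
These are the contact equation, marginality and the quotient formula. Marginality at $t=0$ gives $J_2=1/\beta$. The invariants $a_j(\beta)=\partial_y^{2j}\phi(0,0)$, $j\ge1$, therefore begin with
$$a_1=1,\qquad a_2=-2,\qquad a_3=4J_2J_6/J_4^2.$$

### 1.3 The seventh-power law

**Theorem 1 (The Rizzo–Crisanti formula).** *There are absolute constants $C,\tau_0>0$ with the following property. Let $\beta_i^{-1}=1-\tau_i$ with distinct $\tau_1,\tau_2\in(0,\tau_0]$, and put $\tau=\max_i\tau_i$. For $0<|r|\le(1-C\tau)\min_i\tau_i$,*
$$\left|\frac{I(r)}{\frac{12}{35}|r|^7(\tau_1-\tau_2)^2}-1\right|\le C\tau.$$

The temperatures may be arbitrarily close to each other. Since $q_{\beta_i}=\tau_i(1+O(\tau))$, the range of $r$ is asymptotically the whole common support of the two Parisi measures.

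From now on a subscript $i$ refers to $\beta_i$.

**Theorem 2 (Every pair of temperatures).** *Let $\beta_1,\beta_2>1$ be distinct.*

(a) *The index $k=\min\{j:a_j(\beta_1)\ne a_j(\beta_2)\}$ is finite, and $k\ge3$.*

(b) *Put $\kappa=a_k(\beta_1)-a_k(\beta_2)$. As $r\to0$,*
$$I(r)=\frac{w_1w_2}{w_1+w_2}\,\frac{\kappa^2}{(2k+1)\,(2k-1)!}\left(\frac{|r|}{\sqrt{\lambda_1\lambda_2}}\right)^{2k+1}\bigl(1+O(|r|)\bigr).$$

(c) *For every $\beta_1>1$ and $\bar\beta<\infty$, the exponent $2k+1$ equals seven for all but finitely many $\beta_2\in(1,\bar\beta]$.*

### 1.4 How the proofs work

The method comes from Pei's evaluation of the upper deviations of the free energy [Pei26]. There the bottom of the Parisi measure is perturbed by a constraint. The Itô identities, marginality and the sign (F4) reduce the defect in the contact equation to an explicit polynomial, whose area gives the cost. We apply this local calculus to another perturbation at the bottom, the coupling to a second temperature.

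If the two systems shared their first $s$ units of time, they would have to satisfy a cross contact equation $\mathbb Eu_1u_2=t$. Its defect is $\frac12\mathbb E(u_1-u_2)^2$. A mismatch of fourth derivatives would make this of order $t^3$ and suggest a cost of order $s^5$. But the two clocks may run at different speeds, and the dilation by $\lambda_i$ removes that mismatch. What remains of $\phi_1-\phi_2$ is, to leading order, a heat polynomial of degree $2k\ge6$. The defect becomes $S(t)/2$, and the cost is a weighted area under it:
$$S(t)=\frac{\kappa^2t^{2k-1}}{(2k-1)!},\qquad\mathcal I(s)=\bar w\int_0^stS(t)\,dt,\qquad\bar w=\frac{w_1w_2}{w_1+w_2}.\tag{1.5}$$

An interpolation bound shows that the cost is at least this large. For the converse we run the two optimal diffusions with Brownian motions separated by a small angle $\vartheta(t)$. Each marginal stays exactly optimal, and only some energy is lost. The best angle solves a linear differential equation, and its loss is again (1.5).

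### 1.5 Organization

Section 2 deduces both theorems from four inputs. Section 3 compares the two normal forms at the origin. Sections 4–7 prove the inputs in order. Section 8 discusses earlier work and open questions.

## 2. Proof of Theorems 1 and 2

### 2.1 Four inputs

Put $f=\phi_1-\phi_2$ and $t_*=\min\{1,q_{\beta_1}/\lambda_1,q_{\beta_2}/\lambda_2\}$. To track uniformity, let $K\ge1$ be such that $K^{-1}\le w_1/w_2\le K$ and
$$|\partial_y^n\phi_i|\le K,\qquad|\partial_y^nf|\le K|\kappa|\qquad\text{on }[0,t_*]\times\mathbb R,\quad1\le n\le2k+2.\tag{B}$$
Such a $K$ exists whenever $k<\infty$, and then $|\kappa|\le2K$. In statements that assume (B), constants depend only on $k$ and $K$.

**Proposition 2.1 (Lower bound on the cost).** *Assume (B). If $0<s<t_*$ and $s\le1/C$, then $I(\sqrt{\lambda_1\lambda_2}\,s)\ge(1-Cs)\,\mathcal I(s)$.*

**Proposition 2.2 (Upper bound on the cost).** *Assume (B). Let $\bar s<t_*$, let $\vartheta:[0,\bar s]\to[0,1]$ be continuous and positive on $(0,\bar s]$, and put $b(t)=\int_0^t\vartheta^2$. There is a continuous function $D$ with*
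$$0\le D(t)\le(1+Ct)\bigl(S'(t)+4tb(t)\bigr)\tag{2.1}$$
*such that, for every $s\in(0,\bar s]$,*
$$I\Bigl(\sqrt{\lambda_1\lambda_2}\int_0^s\bigl(1-\tfrac12D\bigr)\cos\vartheta\,dt\Bigr)\le\bar w\int_0^s\frac{D^2}{8\vartheta^2}\,dt.\tag{2.2}$$

**Proposition 2.3 (Near criticality).** *In the setting of Theorem 1, $k=3$ and (B) holds with an absolute constant $K$. Moreover*
$$\kappa=-24(\tau_1-\tau_2)(1+O(\tau)),\qquad\lambda_i=1+O(\tau),\qquad q_{\beta_i}=\tau_i(1+O(\tau)),$$
*with absolute implied constants.*

**Proposition 2.4 (The invariants).** (a) *The sequence $(a_j(\beta))_{j\ge1}$ determines $\beta>1$.* (b) *The function $a_3$ is real analytic on $(1,\infty)$.*

### 2.2 The optimal angle

**Proposition 2.5.** *Assume (B). There is $C_*=C_*(k,K)$ such that*
$$\bigl|I(\sqrt{\lambda_1\lambda_2}\,s)/\mathcal I(s)-1\bigr|\le C_*s$$
*whenever $0<s\le1/C_*$ and $s(1+C_*s)<t_*$.*

*Proof.* The lower bound is Proposition 2.1. For the upper bound take $\bar s<t_*$ and put
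$$\omega(t)=\bar s^2+8K^2\bar s^3-t^2,\qquad b=\frac S{2\omega},\qquad\vartheta=\sqrt{b'}.$$
Then $b'=S'/(2\omega)+tS/\omega^2$, that is,
$$S'+4tb=2\omega b'.\tag{2.3}$$
Since $k\ge3$, we have $S'\le4K^2\bar s^4$ and $S\le4K^2\bar s^5$ on $[0,\bar s]$, while $\omega\ge8K^2\bar s^3$. Hence $0<b'\le1$ on $(0,\bar s]$ and $b\le\bar s^2$. So Proposition 2.2 applies, and (2.1) gives
$$\int_0^{\bar s}(1-\tfrac12D)\cos\vartheta\,dt\ge\bar s-\tfrac12b(\bar s)-\tfrac12\int_0^{\bar s}D\ge\bar s-C_1\bar s^2.$$
Choose $\bar s=s(1+4C_1s)$, with $4C_1s\le1$. The right side is then at least $s$, so the integral in the argument of $I$ in (2.2) equals $s$ for some upper limit in $(0,\bar s]$. By (2.1)–(2.3),
$$I(\sqrt{\lambda_1\lambda_2}\,s)\le(1+Cs)\,\bar w\int_0^{\bar s}\tfrac12\omega^2b'\,dt.$$
Integrating by parts, with $\omega'=-2t$ and $2\omega b=S$,
$$\int_0^{\bar s}\tfrac12\omega^2b'\,dt=2K^2\bar s^3S(\bar s)+\int_0^{\bar s}tS\,dt=(1+O(s))\int_0^stS\,dt.\qquad\square$$

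### 2.3 The deduction

*Proof of Theorem 2.* Part (a) follows from Proposition 2.4(a), since $a_1$ and $a_2$ are constant. Part (b) is Proposition 2.5 with $s=|r|/\sqrt{\lambda_1\lambda_2}$. By Proposition 2.3, $a_3$ is strictly decreasing on some interval $(1,\beta_0]$. As it is analytic, it takes each value finitely often on $(1,\bar\beta]$. This is (c). $\square$

*Proof of Theorem 1.* By Proposition 2.3, the constant $C_*$ is absolute, $\bar w=\frac12+O(\tau)$, $s=|r|(1+O(\tau))$ and $t_*=(1+O(\tau))\min_i\tau_i$. Proposition 2.5 therefore applies in the stated range of $r$ if $C$ is large and $\tau_0$ is small. The coefficient is
$$\frac12\cdot\frac{24^2}{7\cdot5!}=\frac{12}{35}.\qquad\square$$

## 3. The bottom of two Parisi measures

Assume (B), let $0\le t<t_*$, and put $\rho=|y|+\sqrt t$. Bounds in terms of $\rho$ hold for all $y\in\mathbb R$. For a random variable, $\mathcal O(a)$ means that its $L^p$ norm is at most $C_p|a|$ for every finite $p$.

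By (1.4), $\mathbb EU_i^3\ge1$, so $\gamma_i\le K^2$ and $Y^i_t=\mathcal O(\sqrt t)$. Since $|u_i|,|V_i|\le K|y|$ by parity, it follows that $\gamma_i=O(t)$ and $Y^i_t=B^i_t+\mathcal O(t^{5/2})$, where $B^i$ drives $Y^i$. By (1.3), the second and fourth derivatives of $\phi_i$ are Lipschitz in time. Taylor's formula and then (1.4) give
$$u_i=y+O(\rho^3),\quad U_i=1+O(\rho^2),\quad V_i=-2y+O(\rho^3),\quad\gamma_i=2t+O(t^2).\tag{3.1}$$

Define the heat polynomials by $\sum_nh_n(t,y)z^n=e^{zy-z^2t/2}$. They satisfy $\partial_yh_n=h_{n-1}$, $\partial_th_n=-\frac12h_{n-2}$ and $h_n=O(\rho^n)$. If $\xi,\xi'$ are jointly Gaussian and centered, with variance $t$ and covariance $c$, then
$$\mathbb E\,h_n(t,\xi)h_m(t,\xi')=\mathbf 1_{n=m}\,c^n/n!.\tag{3.2}$$

**Lemma 3.1 (The first mismatch).** *For $n=1,2,3$,*
$$\partial_y^nf=\kappa h_{2k-n}+O(\kappa\rho^{2k+2-n}),\qquad\delta:=\gamma_1-\gamma_2=O(\kappa t^k).$$

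*Proof.* Put $e=f-\kappa h_{2k}$ and $e_j(t)=\partial_y^{2j}e(t,0)$. Then $e$ is even, $e_j(0)=0$ for $1\le j\le k$, and $e_j=O(\kappa)$ for $1\le j\le k+1$. We prove, for $l=1,\dots,k+1$,
$$e_j(t)=O(\kappa t^{l-j})\qquad(1\le j\le l).\tag{3.3}$$
The case $l=1$ is clear. Suppose that (3.3) holds for some $l\le k$. The same bounds then hold for $\partial_y^{2j}f(t,0)$, so Taylor's formula and (B) give
$$\partial_y^nf=O(\kappa\rho^{2l-n})\qquad(1\le n\le2l).\tag{3.4}$$

*Step 1: the order parameters.* Drive $Y^1$ and $Y^2$ by the same Brownian motion. Their drifts differ by
$$\delta\,u_1(t,Y^1)+\gamma_2f_y(t,Y^1)+\gamma_2\bigl\{u_2(t,Y^1)-u_2(t,Y^2)\bigr\}.\tag{3.5}$$
Gronwall's inequality gives $\mathbb E|Y^1_t-Y^2_t|\le C\int_0^t|\delta|+C|\kappa|t^{l+1}$.

Subtract the two quotient formulas in (1.4). The difference of the denominators is $O(\mathbb E|f_{yy}(t,Y^1_t)|+\mathbb E|Y^1_t-Y^2_t|)$, and it enters with the factor $\gamma_2=O(t)$. Hence
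$$|\delta(t)|\le\bigl|\mathbb E\bigl[((V_1+V_2)f_{yyy})(t,Y^1_t)\bigr]\bigr|+C|\kappa|t^l+C\int_0^t|\delta|.\tag{3.6}$$
The expectation is $O(\kappa t^{l-1})$, by (3.4) if $l\ge2$ and by (B) if $l=1$. Gronwall's inequality gives $\delta=O(\kappa t^{l-1})$.

*Step 2: the derivatives at zero.* By (1.3),
$$e_t+\tfrac12e_{yy}=-\tfrac12\bigl\{\delta u_1^2+\gamma_2(u_1+u_2)f_y\bigr\}.$$
Differentiate $2j$ times at $y=0$, where the odd derivatives of $f$ vanish. Step 1 and (3.4) give
$$e_j'=-\tfrac12e_{j+1}+O(\kappa t^{l-j})\qquad(1\le j\le l).$$
Starting from $e_{l+1}=O(\kappa)$, integrate for $j=l,l-1,\dots,1$. This proves (3.3) for $l+1$.

*Step 3: conclusion.* The case $l=k+1$ and Taylor's formula give the expansion of $\partial_y^nf$. Insert it, with (3.1), into (3.6) for $l=k$. The expectation there equals
$$-4\kappa\,\mathbb E[B_th_{2k-3}(t,B_t)]+O(\kappa t^k).$$
The first term vanishes by (3.2), because $2k-3>1$. Hence $\delta=O(\kappa t^k)$. $\square$

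Now let $\vartheta$ and $b$ be as in Proposition 2.2, and let $W$ be a planar Brownian motion. Put
$$\mathbf e_1=(1,0),\qquad\mathbf e_2(t)=(\cos\vartheta(t),\sin\vartheta(t)),\qquad B^i_t=\int_0^t\mathbf e_i\cdot dW.$$
Drive $Y^i$ by the Brownian motion $B^i$, and define
$$U^i_t=U_i(t,Y^i_t),\qquad D(t)=\mathbb E(U^1_t-U^2_t)^2.\tag{3.7}$$

**Lemma 3.2.** *The function $D$ is continuous and satisfies (2.1).*

*Proof.* Continuity follows from dominated convergence. We have $\mathbb E(B^1_t-B^2_t)^2=2\int_0^t(1-\cos\vartheta)\le b(t)$. By (3.5), Lemma 3.1 and Gronwall's inequality,
$$Y^1_t-Y^2_t=B^1_t-B^2_t+\mathcal O\bigl(t^2\sqrt b+|\kappa|t^{k+3/2}\bigr).$$
Write $U^1_t-U^2_t=f_{yy}(t,Y^1_t)+U_2(t,Y^1_t)-U_2(t,Y^2_t)$. By (3.1), the function $U_2+y^2$ has $y$-derivative $O(\rho^3)$. With Lemma 3.1, this gives
$$U^1_t-U^2_t=\kappa h_{2k-2}(t,B^1_t)-2\bigl\{h_2(t,B^1_t)-h_2(t,B^2_t)\bigr\}+\mathcal O\bigl(t^{3/2}\sqrt b+|\kappa|t^k\bigr).$$
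The two main terms are orthogonal by (3.2), since $2k-2>2$. The first has second moment $S'(t)$. With $c=\int_0^t\cos\vartheta$, the second has second moment $4(t^2-c^2)\le8t(t-c)\le4tb$. The error is $\mathcal O(t\sqrt{S'+4tb})$. $\square$

## 4. A rank-one path: proof of Proposition 2.1

We use Talagrand's form of Guerra's bound [Tal07], as stated in [Pan18, Lemma 2], with zero Lagrange multiplier. Take symmetric matrices and exponents
$$0=Q^0\preceq\dots\preceq Q^n=\begin{pmatrix}1&r\\r&1\end{pmatrix},\qquad0\le x_0\le\dots\le x_{n-1}\le1.$$
Let $z^1,\dots,z^n$ be independent centered Gaussian vectors with $\mathbb Ez^j_az^j_b=\beta_a\beta_b(Q^j-Q^{j-1})_{ab}$. Put $\Psi_n=\sum_{a=1}^2L(\sum_jz^j_a)$ and $\Psi_j=x_j^{-1}\log\mathbb E_{z^{j+1}}e^{x_j\Psi_{j+1}}$, read as an expectation if $x_j=0$. Then
$$F(\beta_1)+F(\beta_2)-I(r)\le\Psi_0-\frac14\sum_jx_j\sum_{a,b}\beta_a\beta_b\bigl\{(Q^{j+1}_{ab})^2-(Q^j_{ab})^2\bigr\}.\tag{4.1}$$

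Let $r=\sqrt{\lambda_1\lambda_2}\,s$, $w_+=w_1+w_2$ and $p_i=w_i/w_+$. Write $\bar\gamma,\bar\phi,\bar u$ for the averages of $\gamma_i,\phi_i,u_i$ with weights $p_i$. We discretize a path with two parts.

1. For $0\le t\le s$, take $Q_{ab}=t\sqrt{\lambda_a\lambda_b}$, with exponent $\bar\gamma(t)/w_+$.
2. Then raise each $Q_{ii}$ from $\lambda_is$ to $1$, with exponent $\alpha_{\beta_i}(Q_{ii})$. Each step changes one diagonal entry, and the steps are arranged in increasing order of their exponents.

Exponents are evaluated at left endpoints. They are nondecreasing along the path provided that
$$\bar\gamma(s)/w_+\le\gamma_i(s)/w_i=\alpha_{\beta_i}(\lambda_is)\qquad(i=1,2).$$
This holds for $s\le1/C$, by (3.1) and $w_+/w_i\ge1+1/K$.

Let the mesh tend to zero. The Cole–Hopf recursions converge, by the usual $L^1$ continuity in the exponent. In the second part each step acts on one summand of $\Psi_n$, so this part produces the sum of $\Phi_{\beta_1}(\lambda_1s,\cdot)$ and $\Phi_{\beta_2}(\lambda_2s,\cdot)$. In the first part the two fields are $\beta_i\sqrt{\lambda_i}\,y$ for a single Brownian motion $y$, and that sum equals $w_+\bar\phi(s,y)$. Hence $\Psi_0\to w_+\psi(0,0)$, where
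$$\psi_t+\tfrac12(\psi_{yy}+\bar\gamma\psi_y^2)=0,\qquad\psi(s,\cdot)=\bar\phi(s,\cdot).$$
The first part contributes to the subtracted term of (4.1) the amount
$$\frac{w_+}2\int_0^st\bar\gamma\,dt=\sum_i\frac{\beta_i^2}2\int_0^{\lambda_is}t\alpha_{\beta_i}\,dt.$$
So the whole subtracted term equals the sum of those in the two Parisi formulas. Therefore
$$I(r)\ge w_+(\bar\phi-\psi)(0,0).\tag{4.2}$$

The difference $E=\bar\phi-\psi$ vanishes at time $s$ and solves
$$E_t+\tfrac12E_{yy}+\tfrac12\bar\gamma(\bar u+\psi_y)E_y=-\tfrac12\mathcal R,$$
where
$$\mathcal R=\sum_ip_i\gamma_iu_i^2-\bar\gamma\bar u^2=p_1p_2\bigl\{(p_2\gamma_1+p_1\gamma_2)f_y^2+2\delta\bar uf_y\bigr\}.$$
Thus $E(0,0)=\frac12\int_0^s\mathbb E\mathcal R(t,Z_t)\,dt$, where $dZ=\frac12\bar\gamma(\bar u+\psi_y)\,dt+dB$ and $Z_0=0$. The maximum principle gives $|\psi_y|\le K$, so $Z_t=B_t+O(t^2)$. By Lemma 3.1, (3.1) and (3.2), along $Z$,
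$$\mathbb Ef_y^2=S(t)(1+O(t)),\qquad\mathbb E\,\bar uf_y=O(\kappa t^{k+1}).$$
Since $\delta=O(\kappa t^k)$, we get $\mathbb E\mathcal R=2p_1p_2\,tS(t)(1+O(t))$. As $w_+p_1p_2=\bar w$, (4.2) proves the proposition. $\square$

## 5. Two TAP states: proof of Proposition 2.2

We construct two points of $[-1,1]^N$ with a prescribed overlap and bound the free energy around them from below.

### 5.1 The generalized TAP correction

For a probability measure $\mu$ on $[-1,1]$ with second moment $q$, put
$$\Lambda_\zeta(q,a)=\inf_x\{\Phi_\zeta(q,x)-ax\},$$
$$\mathrm{TAP}_\beta(\mu)=\inf_\zeta\Bigl\{\int\Lambda_\zeta(q,a)\,\mu(da)-\frac{\beta^2}2\int_q^1t\,\zeta([0,t])\,dt\Bigr\}.$$
For $m\in[-1,1]^N$ with empirical measure $\mu_m$, put $\mathcal T_\beta(m)=\beta H_N(m)/N+\mathrm{TAP}_\beta(\mu_m)$. Let $\mathsf B_n(m,\eta)$ be the set of $n$-tuples of configurations for which all $R(\sigma^a,m)$, and all $R(\sigma^a,\sigma^b)$ with $a\ne b$, lie within $\eta$ of $R(m,m)$.

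Chen, Panchenko and Subag proved the following [CPS23, Theorem 1]. Given $\varepsilon'>0$, if $\eta$ is small enough and $n$ is large enough, then with probability tending to one
$$\Bigl|\frac1{nN}\log\sum_{\mathsf B_n(m,\eta)}e^{\beta\sum_aH_N(\sigma^a)}-\mathcal T_\beta(m)\Bigr|<\varepsilon'\quad\text{for all }m\in[-1,1]^N.\tag{5.1}$$

The drift of $X$ is bounded, and $\Phi_{\zeta,x}(t,x)=\mathbb E[\tanh X_1\mid X_t=x]$. Hence
$$C_\beta^{-1}e^{-2x}\le1-\Phi_{\zeta,x}(t,x)\le C_\beta e^{-2x}\qquad(x\ge0),\tag{5.2}$$
uniformly in $\zeta$ and $t$. It follows that $|\partial_a\Lambda_\zeta|\le\frac12\log\{C_\beta/(1-|a|)\}$. Also $\Lambda_\zeta$ is $\beta^2$-Lipschitz in $q$, by (1.2). So the functions $\Lambda_\zeta$ are equicontinuous, and $\mathrm{TAP}_\beta$ is weakly continuous.

**Lemma 5.1 (From two points to pairs of configurations).** *Let $m^1,m^2\in[-1,1]^N$ be random, with $R(m^1,m^2)\to r$ in probability. Suppose that, with probability tending to one,*
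$$\mathcal T_{\beta_1}(m^1)+\mathcal T_{\beta_2}(m^2)\ge F(\beta_1)+F(\beta_2)-A.$$
*Then $I(r)\le A$.*

*Proof.* Fix $\varepsilon>0$, and take $(\sigma^a)\in\mathsf B_n(m^1,\eta)$ and $(\hat\sigma^b)\in\mathsf B_n(m^2,\eta)$. The Gram matrix of the vectors $\sigma^a-m^1$ for the product $R$ has diagonal entries at most $4$, and its other entries are at most $3\eta$ in absolute value. Hence, for every $v$,
$$\frac1n\sum_aR(\sigma^a-m^1,v)^2\le\Bigl(\frac4n+3\eta\Bigr)R(v,v).$$
The same holds for the second tuple. Now
$$R(\sigma^a,\hat\sigma^b)-R(m^1,m^2)=R(\sigma^a-m^1,\hat\sigma^b)+R(m^1,\hat\sigma^b-m^2),$$
so the left side has mean square at most $4(4/n+3\eta)$ over $(a,b)$. For some cyclic shift $c$, the same bound holds over the $n$ pairs $(a,a+c)$.

When $|R(m^1,m^2)-r|<\varepsilon/2$, all but a fraction $\theta=16\varepsilon^{-2}(4/n+3\eta)$ of these pairs therefore have overlap within $\varepsilon$ of $r$. Let $Z\ge Z_N(r,\varepsilon)$ be the unconstrained partition function of the pair. Summing over the shift and over the set of exceptional pairs, the product of the two sums in (5.1) is at most
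$$n2^n\,Z_N(r,\varepsilon)^{(1-\theta)n}Z^{\theta n}.$$
Thus $(1-\theta)N^{-1}\log\{Z_N(r,\varepsilon)/Z\}\ge-A-3\varepsilon'$ with probability tending to one. Both $\theta$ and $\varepsilon'$ can be made arbitrarily small, and Gaussian concentration completes the proof. $\square$

### 5.2 The correction along the Parisi diffusion

Put $\mathcal B(x,z)=L(x+z)-L(x)-L'(x)z\ge0$. Let $\Phi,\tilde\Phi$ solve (1.2) with bounded coefficients $\alpha,\tilde\alpha\ge0$, and let $X,M$ belong to $\alpha$. For $q\in[0,1]$ and $x\in\mathbb R$, put $z=x-X_q+\beta^2\int_q^1(\tilde\alpha-\alpha)M\,dt$. Then
$$\tilde\Phi(q,x)\ge\Phi(q,X_q)+M_q(x-X_q)+\mathbb E\Bigl[\frac{\beta^2}2\int_q^1(\tilde\alpha-\alpha)M^2dt+\mathcal B(X_1,z)\Bigm|X_q\Bigr].\tag{5.3}$$

To see this, start $d\tilde X=\beta^2\tilde\alpha M\,dt+\beta\,dB$ from $\tilde X_q=x$, so that $\tilde X_1=X_1+z$. As in the control representation of [AC15b], Itô's formula and $\tilde\Phi_xM-\frac12\tilde\Phi_x^2\le\frac12M^2$ give
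$$\tilde\Phi(q,x)\ge\mathbb E\Bigl[L(\tilde X_1)-\frac{\beta^2}2\int_q^1\tilde\alpha M^2dt\Bigm|X_q\Bigr].$$
Equality holds when $(\tilde\alpha,x)=(\alpha,X_q)$. Subtract that case, and use $L'(X_1)=M_1$ and the martingale property of $M$.

**Lemma 5.2.** *Let $\beta>1$ and $\lambda s\le q_\beta$, and let $\mu$ be the law of $\sqrt\lambda\,u(s,Y_s)$. Then*
$$\mathrm{TAP}_\beta(\mu)\ge F(\beta)-w\int_0^s\mathbb EU(t,Y_t)\,dt.$$

*Proof.* Put $q=\lambda s$ and $\alpha=\alpha_\beta$. Then $\mu$ is the law of $M_q$, and its second moment is $q$. Let $\zeta$ have distribution function $\tilde\alpha$. By (5.3), the expression minimized in $\mathrm{TAP}_\beta(\mu)$ is at least
$$\mathbb E[\Phi_\beta(q,X_q)-M_qX_q]-\frac{\beta^2}2\int_q^1t\alpha\,dt+\frac{\beta^2}2\int_q^1(\tilde\alpha-\alpha)(\Gamma(t)-t)\,dt.$$
The last term is nonnegative by (F2), because $\Gamma(t)=t$ on $[0,q]$. Itô's formula gives
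$$\mathbb E\Phi_\beta(q,X_q)=\Phi_\beta(0,0)+\frac{\beta^2}2\int_0^qt\alpha\,dt,\qquad\mathbb EM_qX_q=\beta^2\int_0^q\bigl(t\alpha+\mathbb E\Phi_{\beta,xx}\bigr)dt.$$
So the first two terms add up to $F(\beta)-\beta^2\int_0^q\mathbb E\Phi_{\beta,xx}\,dt$. This is the claim in the original variables. $\square$

### 5.3 Realizing two martingales

The next lemma is a two-dimensional form of incremental message passing [Mon19, EMS21]. We prove it directly by Bolthausen's conditioning method [Bol14].

**Lemma 5.3.** *Let $\Xi_t$ be a $2\times2$ matrix process, progressively measurable for the filtration of $W$, with $\mathbb E\,\Xi_t\Xi_t^{\mathsf T}=\mathrm{Id}$ for almost every $t$. Let $\ell_1,\ell_2\in L^2([0,s];\mathbb R^2)$ be deterministic, and put $\mathcal M^i=\int_0^s\ell_i\cdot\Xi\,dW$. For every $\eta>0$ there are random $x^1,x^2\in\mathbb R^N$ such that the pairs $(x^1_j,x^2_j)$ are independent copies of $(\mathcal M^1,\mathcal M^2)$ and, with probability tending to one,*
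$$\Bigl|\frac{H_N(x^i)}N-\mathbb E\Bigl[\mathcal M^i\int_0^s\ell_i\cdot dW\Bigr]\Bigr|\le\eta\qquad(i=1,2).$$

*Proof.* Write $H_N(x)=\frac12x\cdot\mathsf Ax$, where $\mathsf A$ is a GOE matrix with off-diagonal variance $1/N$. Its norm is at most $3$ with probability tending to one.

Divide $[0,s]$ into consecutive intervals $I_1,\dots,I_n$ of length $h$. For $1\le j<n$ put
$$(F_{2j-1},F_{2j})=h^{-1/2}\int_{I_j}\Xi\,dW,\qquad(G_{2j-1},G_{2j})=h^{-1/2}\int_{I_{j+1}}dW.$$
Let $\xi$ consist of the path on $I_1$ and the Brownian bridges on the other intervals. It is independent of the standard Gaussian vector $G$, and $(\xi,G)$ determines $W$. The $F_a$ are orthonormal in $L^2$, and $F_a$ is a function of $(\xi,G_1,\dots,G_{a-1})$.

Take $N$ independent copies of $\xi$, independent of $\mathsf A$. Given $g_1,\dots,g_{a-1}\in\mathbb R^N$, define $f_a\in\mathbb R^N$ by applying $F_a$ coordinatewise. Let $v_a$ be the Gram–Schmidt orthogonalization of $f_a$ against $v_1,\dots,v_{a-1}$, with $|v_a|^2=N$; in a degenerate case choose any such orthogonal vector measurably. Let $\Pi_a$ project onto $\{v_1,\dots,v_a\}^\perp$, and put
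$$g_a=\Pi_a\mathsf Av_a+(\mathrm{Id}-\Pi_a)z_a,$$
where $z_a$ is a fresh standard Gaussian vector.

Condition on the copies of $\xi$ and on $(z_b,\mathsf Av_b)_{b<a}$. By rotation invariance and induction, $\Pi_{a-1}\mathsf A\Pi_{a-1}$ is still a GOE matrix on the range of $\Pi_{a-1}$, with the same variance. So $g_a$ is conditionally standard Gaussian, and $v_a\cdot\mathsf Av_a$ is $\mathcal N(0,2N)$. The $N$ rows of $(\xi,g_1,g_2,\dots)$ are therefore independent copies of $(\xi,G)$. Let $x^i$ be the vector of the corresponding copies of $\mathcal M^i$.

The law of large numbers gives $|v_a-f_a|^2/N\to0$. For $b>a$ we have $v_b\cdot\mathsf Av_a=v_b\cdot g_a$. Since $\mathbb EF_aG_b=0$ for $a\le b$, it follows that, in probability and for all $a,b$,
$$N^{-1}f_a\cdot\mathsf Af_b\to\mathbb E[F_aG_b+F_bG_a].$$
Hence $N^{-1}H_N(\sum c_af_a)\to\mathbb E[(\sum c_aF_a)(\sum c_aG_a)]$ for fixed coefficients $c_a$.

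Take $(c_{2j-1},c_{2j})=h^{-1/2}\int_{I_j}\ell_i\,dt$. As $n\to\infty$, the Itô isometry gives $\sum c_aF_a\to\mathcal M^i$ and $\sum c_aG_a\to\int_0^s\ell_i\cdot dW$ in $L^2$. Moreover $N^{-1}|x^i-\sum c_af_a|^2\to\mathbb E(\mathcal M^i-\sum c_aF_a)^2$ as $N\to\infty$. The bound on $\|\mathsf A\|$ proves the lemma for $n$ large. $\square$

### 5.4 The loss of energy

*Proof of Proposition 2.2.* Take $D$ from (3.7); Lemma 3.2 gives (2.1). By marginality, $\mathbb E(U^i_t)^2=1$, so $\mathbb EU^1_tU^2_t=1-\frac12D\in(0,1]$. Define $\varphi(t)\in[\vartheta(t),\pi/2)$ by
$$\cos\varphi=(1-\tfrac12D)\cos\vartheta.$$
Then $(\varphi-\vartheta)\sin\vartheta\le\cos\vartheta-\cos\varphi=\frac12D\cos\vartheta$, so
$$0\le\varphi-\vartheta\le\frac D{2\tan\vartheta}\le\frac D{2\vartheta}.\tag{5.4}$$

With $p_i$ as in Section 4, let $\ell_1,\ell_2$ be the unit vectors with polar angles $-p_2(\varphi-\vartheta)$ and $\vartheta+p_1(\varphi-\vartheta)$. For $t>0$ they make the angle $\varphi>0$, so they form a basis. Define $\Xi_t$ by
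$$\Xi_t^{\mathsf T}\ell_i=U^i_t\,\mathbf e_i\qquad(i=1,2).$$
By the choice of $\varphi$, we have $\mathbb E[U^i_tU^j_t]\,\mathbf e_i\cdot\mathbf e_j=\ell_i\cdot\ell_j$ for all $i,j$. Hence $\mathbb E\,\Xi_t\Xi_t^{\mathsf T}=\mathrm{Id}$. Lemma 5.3 applies, and by (1.3)
$$\mathcal M^i=\int_0^sU^i\,dB^i=u_i(s,Y^i_s).$$

Put $m^i=\sqrt{\lambda_i}\,x^i\in[-1,1]^N$. Then $R(m^1,m^2)\to r:=\sqrt{\lambda_1\lambda_2}\int_0^s\cos\varphi\,dt$, and $\mu_{m^i}$ converges to the measure of Lemma 5.2. With probability tending to one, the energy $\beta_iH_N(m^i)/N$ is within $w_i\eta$ of
$$w_i\int_0^s\mathbb EU^i_t\;\mathbf e_i\cdot\ell_i\,dt.$$
Apply Lemmas 5.1 and 5.2 with the continuity of $\mathrm{TAP}_\beta$, and let $\eta\downarrow0$. Since $\mathbb EU^i_t\le1$,
$$I(r)\le\sum_iw_i\int_0^s\mathbb EU^i_t\,(1-\mathbf e_i\cdot\ell_i)\,dt\le\frac{w_1p_2^2+w_2p_1^2}2\int_0^s(\varphi-\vartheta)^2dt.$$
Here $w_1p_2^2+w_2p_1^2=\bar w$, and (5.4) gives (2.2). $\square$

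## 6. Near criticality: proof of Proposition 2.3

In this section all constants are absolute, $\mathsf P_t$ is the heat semigroup with generator $\frac12\partial_x^2$, and $\|\cdot\|$ is the $C^7_b(\mathbb R)$ norm. Put
$$\theta_i=\beta_i^2q_{\beta_i},\qquad v_i(t,x)=\partial_x\Phi_{\beta_i}(t/\beta_i^2,x),\qquad\hat\alpha_i(t)=\alpha_{\beta_i}(t/\beta_i^2).$$
Then $v_i(\theta_i,\cdot)=\tanh$, and for $0\le t\le\theta_i$,
$$v_i(t)=\mathsf P_{\theta_i-t}\tanh+\frac12\int_t^{\theta_i}\hat\alpha_i(t')\,\partial_x\mathsf P_{t'-t}\bigl[v_i(t')^2\bigr]dt'.\tag{6.1}$$
On $[0,\theta_i)$ the quotient formula reads $\hat\alpha_i=\mathbb Ev_{i,xx}^2/(2\mathbb Ev_{i,x}^3)$, along the diffusion with drift $\hat\alpha_iv_i$. Its denominator is at least $2\beta_i^{-3}$.

At $q=q_\beta$, marginality gives $\beta^{-2}=\mathbb E(1-M_q^2)^2\le1-q$. Hence $\theta_i\le\beta_i^2-1=O(\tau)$. The quotient formula and $|v_{i,xx}|\le C|x|$ give $\hat\alpha_i=O(\theta_i)$ on $[0,\theta_i)$. So (6.1) yields, in norm,
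$$v_i(0)=\tanh+\tfrac12\theta_i\tanh''+O(\theta_i^2).\tag{6.2}$$

*A contraction.* By symmetry assume $\varepsilon:=\theta_1-\theta_2\ge0$. Put
$$\Delta=\sup_{t\le\theta_2}\|v_1(t)-v_2(t)\|,\qquad\Delta'=\sup_{t<\theta_2}|\hat\alpha_1(t)-\hat\alpha_2(t)|.$$
Subtract the two equations (6.1) and use $\|\partial_x\mathsf P_tg\|\le t^{-1/2}\|g\|$. For $t\le\theta_2$,
$$\bigl\|v_1(t)-v_2(t)-\tfrac12\varepsilon\tanh''\bigr\|\le C\tau(\varepsilon+\Delta+\Delta').$$
Driven by one Brownian motion, the two diffusions differ by at most $C\tau(\Delta+\Delta')$. The quotient formula then gives $\Delta'\le C\Delta+C\tau\Delta'$. For small $\tau$ these inequalities imply $\Delta+\Delta'\le C\varepsilon$. Therefore
$$v_1(t)-v_2(t)=\tfrac12\varepsilon\tanh''+O(\tau\varepsilon)\qquad(0\le t\le\theta_2).\tag{6.3}$$

*The invariants.* The derivatives of $\tanh$ of orders $1,3,5,7$ at zero are $1,-2,16,-272$. By (6.2), $(J_2,J_4,J_6)=(1,-2,16)+O(\tau)$. By (6.3),
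$$(J_2,J_4,J_6)(\beta_1)-(J_2,J_4,J_6)(\beta_2)=\varepsilon\,(-1,8,-136)+O(\tau\varepsilon).$$
Since $J_2(\beta_i)=1-\tau_i$, we get $\varepsilon=(\tau_1-\tau_2)(1+O(\tau))$, and (6.2) gives $\theta_i=\tau_i(1+O(\tau))$. From $\lambda=2J_2^3/|J_4|$ we get $\lambda_i=1+O(\tau)$ and $\lambda_1-\lambda_2=O(\varepsilon)$. From $a_3=4J_2J_6/J_4^2$,
$$a_3(\beta_1)-a_3(\beta_2)=16\bigl(-1-\tfrac{17}2+8\bigr)\varepsilon+O(\tau\varepsilon)=-24\,\varepsilon\,(1+O(\tau)).$$
So $k=3$, and $\kappa$ is as claimed.

*Condition (B).* We have $u_i(t,y)=\lambda_i^{-1/2}v_i(c_i^2t,c_iy)$, where $c_i=\beta_i\sqrt{\lambda_i}=1+O(\tau)$ and $c_1-c_2=O(\varepsilon)$. The bounds on $\phi_i$ follow from (F1).

For $n\ge1$, the function $\partial_x^nv_1$ solves a linear backward equation with bounded drift and potential. Its source is a combination of products of derivatives of orders $1$ to $n-1$, and its terminal value is $O(e^{-2|x|})$. The Feynman–Kac formula and induction give $|\partial_x^nv_1|\le C_ne^{-2|x|}$. All derivatives of $v_1$ are also Lipschitz in time.

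For $t\le t_*$ we have $c_i^2t\le\theta_i\le\theta_1$. So replacing $(\lambda_1,c_1)$ by $(\lambda_2,c_2)$ in the formula for $u_1$ changes it by $O(\varepsilon)$ in norm. By (6.3), so does replacing $v_1$ by $v_2$ afterwards. Hence $\|f_y(t,\cdot)\|\le C\varepsilon\le C|\kappa|$. $\square$

## 7. The invariants: proof of Proposition 2.4

### 7.1 The invariants determine the temperature

We first recall why $u(0,\cdot)$ is real analytic. For small $T$, the function $v(t)=u(T-t,\cdot)$ is the unique bounded solution of
$$v(t)=\mathsf P_tv(0)+\frac12\int_0^t\gamma(T-t')\,\partial_y\mathsf P_{t-t'}[v(t')^2]\,dt'.$$
Suppose that $g$ is holomorphic and bounded by one on $|\operatorname{Im}z|<\sqrt{t'}$, or bounded by one on $\mathbb R$ if $t'=0$. Since $\sqrt t-\sqrt{t'}\le\sqrt{t-t'}$, a shift of contour bounds $\mathsf P_{t-t'}g$ by $C$, and its derivative by $C(t-t')^{-1/2}$, on $|\operatorname{Im}z|<\sqrt t$. For small $T$ the Picard iterates therefore converge uniformly on these strips. So $v(T)=u(0,\cdot)$ is analytic.

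If $a_j(\beta_1)=a_j(\beta_2)$ for all $j$, it follows that $u_1(0,\cdot)=u_2(0,\cdot)$. By (5.2), $\lambda_i^{-1/2}-u_i(0,y)$ is comparable to $e^{-2\beta_i\sqrt{\lambda_i}\,y}$ as $y\to\infty$. The limit gives $\lambda_1=\lambda_2$, and the rate then gives $\beta_1=\beta_2$. This proves (a).

### 7.2 Dependence on the temperature

We apply the analytic implicit function theorem to the quotient formula.

*Step 1: the equation.* Fix $\beta>1$ and write $q=q_\beta$, $\alpha=\alpha_\beta$. Put $c_\beta=\beta\sqrt q$, and let $g_\beta\in C^1[0,1]$ be the continuous extension of $c_\beta\alpha(qt)$, $t<1$. For $(g,c)=(g_\beta,c_\beta)$, the function $v(t,z)=\Phi_{\beta,x}(qt,c_\beta z)$ solves
$$v(t)=\mathsf P_{1-t}\tanh(c\,\cdot)+\frac12\int_t^1g(t')\,\partial_z\mathsf P_{t'-t}[v(t')^2]\,dt'.$$
Regard this as an equation for a continuous path in the space of functions with eight bounded, uniformly continuous derivatives. Allow complex $g\in C[0,1]$ and $\operatorname{Re}c>0$. The right side is holomorphic in $(v,g,c)$. Its derivative in $v$ is a Volterra operator with kernel $O((t'-t)^{-1/2})$, so it has spectral radius zero. Hence, near $(g_\beta,c_\beta)$, there is a solution $v$, odd in $z$ and holomorphic in $(g,c)$.

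For a polynomial $p$ in $v_z$ and $v_{zz}$, put
$$\langle p\rangle_t=\mathbb E\Bigl[p(t,B_t)\exp\Bigl(\int_0^tgv\,dB-\frac12\int_0^tg^2v^2dt'\Bigr)\Bigr],$$
with $v$ evaluated along $B$. For real parameters, Girsanov's theorem identifies this with the expectation along the diffusion with drift $gv$. It is holomorphic in $(g,c)$. By Itô's formula it is Lipschitz in $t$, locally uniformly in $(g,c)$. By Cauchy's estimate, its differential maps bounded sets to equi-Lipschitz families, and so is compact into $C[0,1]$.

The map
$$\mathcal F(g,c,\beta')=\Bigl(g-\frac{\langle v_{zz}^2\rangle}{2\langle v_z^3\rangle},\ c-\beta'v_z(0,0)\Bigr)$$
is therefore analytic. It vanishes at $(g_\beta,c_\beta,\beta)$ by (1.4), and its differential in $(g,c)$ there is the identity plus a compact operator.

*Step 2: the differential is injective.* Let $(\dot g,\dot c)$ be a real element of its kernel, with $\dot c\ge0$. Then $\dot g$ is Lipschitz, and $\dot g(0)=0$ because $v_{zz}(0,0)=0$. The function $g_\beta$ is nondecreasing with positive slope at zero, by (1.4) and (F4). So $g_\epsilon=g_\beta+\epsilon\dot g$ is nonnegative for small $\epsilon>0$.

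Put $c_\epsilon=c_\beta+\epsilon\dot c$ and $q_\epsilon=c_\epsilon^2/\beta^2\ge q$. Define $\alpha_\epsilon(t)=g_\epsilon(t/q_\epsilon)/c_\epsilon$ for $t<q_\epsilon$, and $\alpha_\epsilon=1$ on $[q_\epsilon,1]$. Undoing the scaling gives the solution of (1.2) with coefficient $\alpha_\epsilon$. Let $\Gamma_\epsilon$ be its function $\Gamma$.

Since $\mathcal F(g_\epsilon,c_\epsilon,\beta)=O(\epsilon^2)$, the Itô identities in (F1) give $\Gamma_\epsilon'(0)=1+O(\epsilon^2)$, and $\Gamma_\epsilon''=O(\epsilon^2)$ on $[0,q_\epsilon)$. Also $\Gamma(t)=t$ on $[0,q]$, and $\Gamma'$ is Lipschitz. Hence $\Gamma_\epsilon-\Gamma=O(\epsilon^2)$ on $[0,q_\epsilon]$. The function $\alpha_\epsilon-\alpha$ is supported in this interval and has $L^1$ norm $O(\epsilon)$.

Apply (5.3) at time zero with $x=0$, to $(\alpha,\alpha_\epsilon)$ in both orders, and add:
$$\mathbb E\,\mathcal B\Bigl(X_1,\beta^2\int_0^1(\alpha_\epsilon-\alpha)M\,dt\Bigr)\le\frac{\beta^2}2\int_0^1(\alpha_\epsilon-\alpha)(\Gamma_\epsilon-\Gamma)\,dt=O(\epsilon^3).$$
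The signed measures $\epsilon^{-1}(\alpha_\epsilon-\alpha)\,dt$ converge weakly to a measure $\nu$ on $[0,q]$, with
$$\nu(\{q\})=-2\beta^{-2}c_\beta\,\dot c\;\zeta_\beta(\{q\}).$$
Divide the inequality by $\epsilon^2$. Fatou's lemma and $L''>0$ give $\int M\,d\nu=0$ almost surely. Multiplying by $M_t$ and taking expectations gives $\int\min(t,t')\,\nu(dt')=0$ for all $t\le q$. So $\nu$ vanishes on $(0,q]$. The atom in (F3) forces $\dot c=0$. Then $\nu$ has density $\dot g(t/q)/c_\beta$, so $\dot g=0$.

*Step 3: conclusion.* By the Fredholm alternative the differential is invertible. The zeros of $\mathcal F$ near $(g_\beta,c_\beta,\beta)$ therefore form an analytic curve parametrized by $\beta'$.

It remains to check that $(g_{\beta'},c_{\beta'})\to(g_\beta,c_\beta)$ as $\beta'\to\beta$. Compactness and uniqueness of the minimizer give $\zeta_{\beta'}\to\zeta_\beta$ weakly. By the uniform bound on the atom in (F3), every limit point of $q_{\beta'}$ is an atom of $\zeta_\beta$, and so equals $q_\beta$. The functions $g_{\beta'}$ thus converge pointwise on $[0,1)$. They are equi-Lipschitz, by the quotient formula, (F1) and Itô's formula, so they converge uniformly.

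The curve therefore consists of the Parisi solutions. Hence $a_3=4\,v_z\,\partial_z^5v/v_{zzz}^2$, evaluated at the origin, is analytic in $\beta'$. $\square$

## 8. Earlier work and open questions

### 8.1 Earlier work

The strategy of reading an exact exponent and constant from the derivatives at the origin, through marginality and the sign of the fourth derivative, is taken from [Pei26], which treats one system. The quotient formula is in [AC15a, proof of Theorem 2].

Two-replica paths that begin with a common field and a reduced exponent go back to [FPV92] and [Tal06]. Panchenko used this interpolation at two temperatures in his "coupled" case [Pan16]. The replica ansatz of [Riz01, RC03] already lets the three overlap functions differ near the origin, and our dilation plays that role.

Constructions by orthogonal increments are due to Subag [Sub21], Montanari [Mon19], and El Alaoui, Montanari and Sellke [EMS21]. Branching versions at one temperature appear in [EM20, Sel21]. Lemma 5.2 is a direct form of the description of ancestor states in [CPS23]. Its use of the optimal martingale as a certificate is close to [Mou23].

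What this paper adds is the comparison of two normal forms in Lemma 3.1, the gradual decorrelation in Proposition 2.2, and the angle (2.3) that makes the two bounds meet.

### 8.2 Inputs and open questions

Theorem 2 takes (F3) and (F4) from preprints. Theorem 1 needs only interval support for $\beta$ near one, which is also Zhou's theorem [Zho26], and in that range (F4) follows from (6.2).

We do not know whether exceptional pairs occur in Theorem 2(c). They are absent exactly when $a_3$ is strictly decreasing on all of $(1,\infty)$. Our results are quenched, with $N\to\infty$ taken first. They do not address the disorder-averaged probability, or overlaps and temperature differences that shrink with $N$.
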